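\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rk}{rk}
\newcommand{\F}{\mathcal F}
\newcommand{\QQ}{\mathbb Q}

\title{On the volume of the moduli part of a foliation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a sharp volume inequality for the moduli part of an arbitrary foliation on a pair of log general type, and for quotients of tensor powers of $\Omega^p_X$. We also show that the canonical class of a foliation on a manifold of general type has numerical dimension at least the rank of the foliation.
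\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

To a generically log canonical fibration $f\colon (X,B)\to Z$, Shokurov \cite{Sho} attaches a moduli part
\[
M_X=K_X+B-f^*(K_Z+B_Z).
\]
Filipazzi and Spicer \cite[Conjecture 1.1]{FS} proposed two ways to measure its positivity on a suitable model: it should become semi-ample after a small perturbation coming from the base, and it should satisfy
\begin{equation}\label{eq_FS}
\kappa(M_X)\geq \kappa(X/Z,B)+{\rm var}(X/Z,B).
\end{equation}
For locally stable families of good minimal models they reduced the first prediction to the b-semi-ampleness conjecture, which has since been proven in \cite{BFMT}.

On an equidimensional model satisfying Property $(*)$ we have $M_X\sim_\QQ K_\F+B^h$, where $\F$ is the foliation by the fibres and $B^h$ is the non-invariant part of $B$ \cite[Proposition 3.6]{ACSS}. The right hand side makes sense for every foliation, and we call it the \emph{moduli part} of $\F$. When the leaves are not algebraic there are no direct images and no moduli space of fibres. The main general result is then the theorem of Campana and P\u{a}un \cite{CP}: on a log smooth pair, the moduli part is pseudo-effective if $K_X+B$ is. It does not say how positive the moduli part must be.

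We give a sharp answer to this question. No assumption is made on the leaves or on the singularities of the foliation, and nothing is required to be nef.

\begin{theorem}\label{thm_vol}
Let $(X,B)$ be a projective log canonical pair, and let $\F$ be a foliation of rank $r$ on $X$ such that $M=K_\F+B^h$ is $\QQ$-Cartier. Then for all $t\geq 0$
\[
\vol(K_X+B+tM)\geq (1+t)^r\vol(K_X+B).
\]
\end{theorem}

For a fibration as above, setting $\epsilon=1/(1+t)$ turns this into a statement about perturbations from the base:
\[
\vol\bigl(M_X+\epsilon f^*(K_Z+B_Z)\bigr)\geq \epsilon^{\dim Z}\vol(K_X+B),\qquad 0<\epsilon\leq 1.
\]

The same method extends the first term of \eqref{eq_FS} to all foliations, in every Kodaira dimension. Here $\nu$ is the numerical dimension of \cite{BDPP}, recalled in \S\ref{s_nu}. It cannot be replaced by $\kappa$, see Example~\ref{ex_balls}.

\begin{theorem}\label{thm_nu}
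Let $(X,B)$ be a projective klt pair with $\kappa(K_X+B)\geq 0$, and let $\F$ be a foliation on $X$ such that $M=K_\F+B^h$ is $\QQ$-Cartier. Let $k$ be the generic rank, along the leaves of $\F$, of the Iitaka fibration of $K_X+B$. Then $M$ is pseudo-effective and $\nu(M)\geq k$.
\end{theorem}

Integrability plays no role in the proofs, and both results have a version for arbitrary tensors.

\begin{theorem}\label{thm_tensor}
Let $X$ be a projective manifold of dimension $n$, let $1\leq p\leq n$ and $m\geq 1$, and let $\mathcal Q\neq 0$ be a torsion free quotient of $(\Omega^p_X)^{\otimes m}$. Set $M=c_1(\mathcal Q)/(m\rk\mathcal Q)$. Then
\begin{enumerate}
\item $\vol(K_X+tM)\geq (1+t)^p\vol(K_X)$ for all $t\geq 0$; and
\item if $\kappa(X)\geq 0$, then $M$ is pseudo-effective and $\nu(M)\geq p+\kappa(X)-n$.
\end{enumerate}
\end{theorem}

For $X$ of general type, item (1) interpolates between two known theorems. Its derivative at $t=0$ is the semistability of $\Omega^p_X$ with respect to the canonical class \cite{Eno,Gue}. Letting $t\to\infty$ recovers the pseudo-effectivity of $\det\mathcal Q$ from \cite{CP}.

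Since the canonical volumes of manifolds of general type of a given dimension are bounded away from zero \cite[Theorem 1.3]{HMX}, we obtain the following.

\begin{corollary}\label{cor}
Let $\F$ be a foliation of rank $r$ on a projective manifold $X$ of general type and of dimension $n$.
\begin{enumerate}
\item We have $\nu(K_\F)\geq r$. In particular, if $\F$ has corank one, then either $K_\F$ is big or $\nu(K_\F)=n-1$.
\item We have $\vol(K_X+tK_\F)\geq v_n(1+t)^r$ for all $t\geq0$, where $v_n>0$ depends only on $n$.
\end{enumerate}
\end{corollary}

On surfaces, item (1) is part of the classification of McQuillan and Brunella \cite{McQ,Bru}. In higher dimensions the closest work is that of Golota \cite{Gol}. He studies corank one foliations with $K_\F$ not big on varieties of general type, either on threefolds when the algebraic part is non-trivial, or when the foliation is regular in codimension two. For $K_\F\equiv 0$, the resulting bound $\kappa(X)\leq n-r$ follows from Bogomolov's inequality, as in \cite{BL}.

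Finally, on canonically polarised manifolds equality in Theorem~\ref{thm_vol} detects the foliations which are locally products.

\begin{theorem}\label{thm_equality}
Let $X$ be a projective manifold of dimension $n$ with $K_X$ ample, and let $\F$ be a possibly singular foliation of rank $0<r<n$. The following are equivalent:
\begin{enumerate}
\item $\vol(K_X+tK_\F)=(1+t)^r\vol(K_X)$ for some $t>0$;
\item $K_\F$ is nef, $\nu(K_\F)=r$ and $(K_X-K_\F)^{n-r+1}\equiv 0$;
\item the universal cover of $X$, with its K\"ahler--Einstein metric, is a product $X_1\times X_2$, and $\F$ lifts to the foliation with leaves $X_1\times\{x\}$.
\end{enumerate}
\end{theorem}

\begin{remark}
The last condition in (2) holds for every regular foliation, by Bott's vanishing theorem \cite{Bott}. Thus a regular foliation on $X$ with $K_\F$ nef satisfies $\nu(K_\F)\geq r+1$ unless it is locally a product. This is the only part of the variation term in \eqref{eq_FS} that we prove: we do not classify the singular foliations with $\nu(K_\F)=r$. Nor do we bound $\vol(K_\F)$ itself from below, which on surfaces is a question of Hacon and Langer \cite{HL}.
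\end{remark}

The idea of the proof is to transport the K\"ahler--Einstein volume form of $(X,B)$ into the class $K_X+B+tM$ by Yau's theorem. A Chern--Weil estimate then controls $r$ eigenvalues of the first metric with respect to the second, and the arithmetic--geometric mean inequality converts this into a bound on volumes. Estimating slopes with metrics of prescribed Ricci curvature goes back to Enoki \cite{Eno}, see also \cite{Cao,Gue}. The last step is modelled on the Monge--Amp\`ere proof of the Khovanskii--Teissier inequalities, due to Gromov and Demailly, see \cite{Dem93}. As $K_X+B+tM$ need not be nef, the argument takes place on birational models of $X$, whose discrepancies are controlled in \S\ref{s_fujita}.

\section{Preliminaries}

All varieties are complex and projective, and divisors have rational coefficients unless stated otherwise. We follow \cite{KM} for pairs and their singularities. The letter $n$ always denotes the dimension. We write $D^+$ for the positive part of a divisor $D$, and $\|\cdot\|$ for the total variation of a measure. We set $dd^c=\frac{i}{2\pi}\partial\bar\partial$ and normalise curvature forms so that they represent Chern classes.

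\subsection{Foliations and polyvector fields}

A foliation $\F$ of rank $p$ on a normal variety $X$ is given by a saturated subsheaf $T_\F\subset T_X$ of rank $p$ which is stable under the Lie bracket. Its canonical divisor is defined by $\mathcal O_X(-K_\F)\cong\det T_\F$. A prime divisor is \emph{invariant} if $T_\F$ is tangent to it at its general point. For a divisor $D$, we obtain $D^h$ by discarding the invariant components.

If $X$ is smooth, then $T_\F$ is a subbundle away from a closed subset ${\rm Sing}\,\F$ of codimension at least two. The inclusion $\det T_\F\subset\bigwedge^pT_X$ defines a section of $\bigwedge^pT_X\otimes\mathcal O_X(K_\F)$, the \emph{Pfaff field} of $\F$.

The next definition lets us treat foliations and tensors together.

\begin{definition}
A \emph{triple of degree $p$} is a triple $(X,D,\sigma)$, where $X$ is smooth, $D$ is a divisor with simple normal crossing support and coefficients in $(-\infty,1)$, and
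\[
0\neq\sigma\in H^0\bigl(X,(\textstyle\bigwedge^pT_X)^{\otimes m}\otimes\mathcal O_X(L)\bigr)
\]
for some $m\geq1$ and some Cartier divisor $L$. We require it to be of one of the following two types, and define its \emph{moduli part} $M$ accordingly.
\begin{enumerate}
\item[(F)] $m=1$, $L=K_\F$ and $\sigma$ is the Pfaff field of a foliation $\F$. We set $M=K_\F+(D^+)^h$.
\item[(T)] $D\leq 0$. We set $M=L/m$.
\end{enumerate}
\end{definition}

Decreasing $D$ does not increase $M$.

\begin{lemma}\label{lem_pullback}
Let $(X,D,\sigma)$ be a triple with moduli part $M$, let $\pi\colon Y\to X$ be a log resolution of $(X,D)$, and write $K_Y+D_Y=\pi^*(K_X+D)$. Then there is a triple $(Y,D_Y,\sigma_Y)$ of the same type and degree, with $\sigma_Y=\sigma$ wherever $\pi$ is an isomorphism, whose moduli part satisfies
\[
\pi_*M_Y=M\qquad\text{and}\qquad M_Y\leq\pi^*M+2K_{Y/X}.
\]
\end{lemma}

\begin{proof}
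Since $(X,D)$ is sub-klt, the coefficients of $D_Y=\pi^*D-K_{Y/X}$ are less than $1$. Using $\bigwedge^pT_X\cong\Omega^{n-p}_X\otimes\mathcal O_X(-K_X)$ and pulling back forms, $\sigma$ lifts to a section of $(\bigwedge^pT_Y)^{\otimes m}\otimes\mathcal O_Y(\pi^*L+mK_{Y/X})$.

In type (T) we take this section as $\sigma_Y$. Then $D_Y\leq0$ and $M_Y=\pi^*M+K_{Y/X}$.

In type (F) we divide it by its divisorial zeros, which are exceptional. This gives the Pfaff field of the induced foliation $\F_Y$, and shows that $K_{\F_Y}\leq\pi^*K_\F+K_{Y/X}$. As $X$ is smooth, every exceptional divisor has coefficient at least $1$ in $K_{Y/X}$. Hence $(D_Y^+)^h\leq\pi^*(D^+)^h+K_{Y/X}$.
\end{proof}

Let $\omega$ be a K\"ahler form on $X$. A real $(1,1)$-form $\beta$ defines a self-adjoint endomorphism of $(T_X,\omega)$, which acts on $(\bigwedge^pT_X)^{\otimes m}$ as a derivation. Away from the zeros of $\sigma$ we set
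\[
\tau_\omega(\beta)=\frac{\langle\beta\cdot\sigma,\sigma\rangle_\omega}{m\,|\sigma|^2_\omega}.
\]
This is linear in $\beta$. In type (F) it is the trace of $\beta|_{T_\F}$ with respect to $\omega|_{T_\F}$. If $\beta\geq0$ has eigenvalues $b_1\leq\dots\leq b_n$ with respect to $\omega$, then diagonalising $\beta$ gives
\begin{equation}\label{eq_tau}
0\leq b_1+\dots+b_p\leq\tau_\omega(\beta)\leq\tr_\omega\beta .
\end{equation}
Recall also that $(\tr_\omega\beta)\,\omega^n=n\,\beta\wedge\omega^{n-1}$.

\subsection{Volumes}\label{s_volumes}

For a birational morphism $\pi\colon Y\to X$ and a divisor $G$ on $Y$ we have $\vol(G)\leq\vol(\pi_*G)$. Now let $X$ be smooth. We use the following results.

\begin{enumerate}
\item[(V1)] The volume is continuous on $N^1(X)_{\mathbb R}$, and of class $C^1$ on the big cone \cite[Theorem A]{BFJ}. We denote its differential at a big class $G$ by $d_G$. By homogeneity and monotonicity, $d_G(G)=n\vol(G)$, and $d_G(A)\geq0$ for $A$ ample.

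\item[(V2)] Let $A$ and $\gamma$ be divisors on $X$ with $A\pm\gamma$ ample. There is a constant $C$ such that, for every birational morphism $\pi\colon Y\to X$ and every nef divisor $H$ on $Y$ with $\pi^*A-H$ pseudo-effective,
\[
\vol(H+s\pi^*\gamma)\geq H^n+ns\,\pi^*\gamma\cdot H^{n-1}-Cs^2\qquad(|s|\leq1).
\]
This is \cite[Corollary 3.4]{BFJ}. Note that $|\pi^*\gamma\cdot H^{n-1}|\leq A^n$.
\end{enumerate}

The remaining facts are needed only in \S\ref{s_equality}. For a pseudo-effective class $G$ and a prime divisor $E$ on a smooth model $\pi\colon Y\to X$, let $o_E(G)$ be the coefficient of $E$ in the negative part of the divisorial Zariski decomposition of $\pi^*G$.

\begin{enumerate}
\item[(V3)] The function $o_E$ is homogeneous and subadditive, and $G$ is nef if and only if $o_E(G)=0$ for all $E$ over $X$. If $T$ is a closed positive current in the class $G$, then $\pi^*T\geq o_E(G)[E]$. See \cite{Nak,Bou04}.

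\item[(V4)] If $G$ is big and $c>o_E(G)$, then $\vol(\pi^*G-cE)<\vol(G)$ \cite[Theorem A]{FKL}.

\item[(V5)] If $T$ is a closed positive current in the class $G\in N^1(X)_{\mathbb R}$, with absolutely continuous part $T_{ac}$, then $\int_XT_{ac}^n\leq\vol(G)$. If closed positive currents $T_j$ converge weakly to $T$, then $T_{ac}^n\geq\liminf T_{j,ac}^n$ almost everywhere. See \cite{Bou02}.
\end{enumerate}

\subsection{Numerical dimension}\label{s_nu}

Let $M$ be a pseudo-effective $\QQ$-Cartier divisor on a normal variety $X$, and let $A$ be ample. Then $\nu(M)$ is the largest integer $k$ for which there exists $c>0$ with the following property. For every $\epsilon>0$ there are a birational morphism $\pi\colon Y\to X$ and a nef divisor $H$ on $Y$ such that
\[
\pi^*(M+\epsilon A)-H\ \text{ is pseudo-effective, and }\ H^k\cdot(\pi^*A)^{n-k}\geq c .
\]
This is the definition by positive intersection products in \cite{BDPP}. It does not depend on $A$, it agrees with the usual definition if $M$ is nef, and $\nu(M)=n$ if and only if $M$ is big.

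If $\rho\colon X'\to X$ is a resolution and $M'$ is a pseudo-effective divisor on $X'$ with $\rho_*M'\leq M$, then $M$ is pseudo-effective and
\begin{equation}\label{eq_nu_push}
\nu(M')\leq\nu(M).
\end{equation}
Indeed, let $A'$ be ample on $X'$ with $\rho^*A-A'$ effective. After increasing $\epsilon$, we may assume that the difference between the pull-back of $M'+\epsilon A'$ and a given nef divisor $H$ is effective. By the negativity lemma \cite[Lemma 3.39]{KM}, the same then holds for the pull-back of $M+\epsilon A$.

\subsection{Monge--Amp\`ere equations}\label{s_MA}

Let $(X,D,\sigma)$ be a triple and write $D=\sum d_iD_i$. Choose sections $s_i$ defining the $D_i$, and Hermitian metrics on $\mathcal O_X(D_i)$ with curvature forms $\theta_i$. Let $\alpha$ be a smooth closed real $(1,1)$-form in the class of $K_X+D$. There is a unique smooth volume form $dV$ such that $\Ric(dV)=\sum d_i\theta_i-\alpha$ and
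\[
\mu_\alpha=\prod|s_i|^{-2d_i}\,dV
\]
is a probability measure. Up to a constant factor, $\mu_\alpha$ is the measure defined by a Hermitian metric on $K_X+D$ with curvature $\alpha$. It is therefore unchanged by the crepant pull-back of Lemma~\ref{lem_pullback}, and $\mu_{\alpha+dd^cu}$ is proportional to $e^u\mu_\alpha$.

For $\delta>0$, let $\mu_{\alpha,\delta}$ be the smooth probability measure proportional to $\prod(|s_i|^2+\delta)^{-d_i}dV$. Since $d_i<1$, the density of $\mu_{\alpha,\delta}$ converges to that of $\mu_\alpha$ in $L^{1+\eta}$ as $\delta\to0$, for some $\eta>0$.

Let $H$ be an ample divisor. We use the following results.

\begin{enumerate}
\item[(M1)] There is a unique K\"ahler form $\omega_\delta$ in the class $H$ with $\omega_\delta^n=(H^n)\mu_{\alpha,\delta}$. If $\alpha$ is K\"ahler, there is also a smooth function $u_\delta$ such that $\alpha+dd^cu_\delta$ is K\"ahler and $(\alpha+dd^cu_\delta)^n=e^{u_\delta}\mu_{\alpha,\delta}$ \cite{Yau}.

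\item[(M2)] As $\delta\to0$, the normalised potentials of $\omega_\delta$ converge uniformly. The limit is the potential of a closed positive current $\omega_0$ \cite{Kol}.

\item[(M3)] If closed positive $(1,1)$-currents $S_\delta$ converge weakly to $S$, then (M2) implies that $S_\delta\wedge\omega_\delta^{n-1}\to S\wedge\omega_0^{n-1}$ weakly. On any manifold, a product of closed positive $(1,1)$-currents with bounded potentials puts no mass on proper analytic subsets. See \cite[Chapter III]{Dem}.
\end{enumerate}

\section{Fujita approximations with small discrepancy}\label{s_fujita}

In this section $X$ is smooth and $G$ is a big divisor on $X$.

\begin{definition}
An \emph{approximation} of $G$ is a sequence of birational morphisms $\pi_j\colon Y_j\to X$ from smooth varieties, together with nef divisors $H_j$ on $Y_j$, such that
\begin{enumerate}
\item $H_j^n\to\vol(G)$; and
\item $\pi_j^*G_j-H_j$ is pseudo-effective for some divisors $G_j$ whose classes converge to that of $G$.
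\end{enumerate}
\end{definition}

\begin{lemma}\label{lem_derivative}
For every approximation of $G$ and every divisor $\gamma$ on $X$ we have $n\,\pi_j^*\gamma\cdot H_j^{n-1}\to d_G(\gamma)$.
\end{lemma}

\begin{proof}
Choose $A$ such that $A\pm\gamma$ and all the $A-G_j$ are ample. By (V2), for $|s|\leq1$,
\[
\vol(G_j+s\gamma)\geq H_j^n+ns\,\pi_j^*\gamma\cdot H_j^{n-1}-Cs^2.
\]
Thus any limit point $\ell$ of the bounded sequence $n\,\pi_j^*\gamma\cdot H_j^{n-1}$ satisfies $\vol(G+s\gamma)\geq\vol(G)+s\ell-Cs^2$. As $s$ may have either sign, $\ell=d_G(\gamma)$.
\end{proof}

Statements like the next one were conjectured by Li \cite{Li}. To our knowledge they have been obtained in recent work on the Yau--Tian--Donaldson conjecture, by Boucksom--Jonsson and by Trusiani. We include a proof, without any claim of novelty.

\begin{proposition}\label{prop_fujita}
There is an approximation of $G$ with $K_{Y_j/X}\cdot H_j^{n-1}\to0$. We may assume in addition that each $H_j$ is ample, and that each $\pi_j$ is a log resolution of a given divisor on $X$.
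\end{proposition}

\begin{proof}
Set $v=\vol(G)$ and let $s>0$ be a small rational number. By Fujita's approximation theorem there are a birational morphism $\pi\colon Y\to X$, with $Y$ smooth, and an ample divisor $H_0\leq\pi^*G$ such that $v-s^2\leq H_0^n\leq v$. By (V2),
\begin{equation}\label{eq_lower}
\vol(H_0+sK_Y)\geq\vol(H_0+s\pi^*K_X)\geq v-O(s),
\end{equation}
where the implied constant depends only on $X$ and $G$.

In particular $K_Y+H_0/s$ is big. Since $H_0/s$ is $\QQ$-linearly equivalent to a klt boundary, this divisor has a log canonical model $Y\dashrightarrow Y^c$ by \cite[Theorem 1.2]{BCHM}. Let $\rho\colon W\to Y$ resolve this map, with $W$ smooth. Then
\[
\rho^*(H_0+sK_Y)=H+E,
\]
where $H$ is the pull-back of an ample divisor on $Y^c$, the divisor $E\geq0$ is exceptional over $Y^c$, and $H^n=\vol(H_0+sK_Y)$.

The divisor
\[
\rho^*\pi^*(G+sK_X)-H=\rho^*(\pi^*G-H_0)+E-s\rho^*K_{Y/X}
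\]
is anti-nef over $X$, and its push-forward to $X$ is effective. By the negativity lemma it is effective. Hence
\begin{equation}\label{eq_upper}
H^n\leq\vol(G+sK_X)=v+s\,d_G(K_X)+o(s).
\end{equation}
By \eqref{eq_lower} and \eqref{eq_upper}, the pairs $(W,H)$ form an approximation of $G$ as $s\to0$.

As $Y\dashrightarrow Y^c$ extracts no divisor, $K_{W/Y}$ is exceptional over $Y^c$. Therefore $E\cdot H^{n-1}=K_{W/Y}\cdot H^{n-1}=0$. The Khovanskii--Teissier inequality and the estimate $H^n-H_0^n=O(s)$ now give
\begin{align*}
s\,K_W\cdot H^{n-1}&=H^n-\rho^*H_0\cdot H^{n-1}\\
&\leq H^n-(H_0^n)^{1/n}(H^n)^{1-1/n}=\tfrac1n(H^n-H_0^n)+O(s^2).
\end{align*}
By \eqref{eq_upper} we get $n\,K_W\cdot H^{n-1}\leq d_G(K_X)+o(1)$. On the other hand, Lemma~\ref{lem_derivative} gives $n\,\rho^*\pi^*K_X\cdot H^{n-1}\to d_G(K_X)$. Since $K_{W/X}\geq0$, it follows that $K_{W/X}\cdot H^{n-1}\to0$.

Pulling $H$ back to a higher model changes none of these intersection numbers. Adding a sufficiently small ample divisor changes them arbitrarily little, and preserves the condition on $G_j$ after we add a small ample divisor to $G_j$. This proves the last assertion.
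\end{proof}

\section{A curvature estimate}

Throughout this section $(X,D,\sigma)$ is a triple with moduli part $M$, and $\alpha\geq0$ is a smooth closed $(1,1)$-form in the class of $K_X+D$.

\begin{proposition}\label{prop_ample}
Let $H$ be an ample divisor and let $\omega_\delta$ be as in {\rm(M1)}. Then
\[
\limsup_{\delta\to0}\int_X\tau_{\omega_\delta}(\alpha)\,\omega_\delta^n\leq n\,M\cdot H^{n-1}.
\]
\end{proposition}

\begin{proof}
We write $\omega=\omega_\delta$ and $\tau=\tau_{\omega_\delta}$.

\medskip
{\bf Step 1.} We bound $\tau(\alpha)$ in terms of $L$ and $D$.

Give $(\bigwedge^pT_X)^{\otimes m}\otimes\mathcal O_X(L)$ the metric induced by $\omega$ and by any smooth metric on $\mathcal O_X(L)$, and let $\Theta$ be its curvature. For $c>0$ we have the standard inequality
\[
dd^c\log(|\sigma|^2+c)\geq-\frac{\langle\Theta\sigma,\sigma\rangle}{|\sigma|^2+c}.
\]
We multiply by $\omega^{n-1}$, integrate, and let $c\to0$ using dominated convergence. As $\omega$ is K\"ahler, the $\omega$-trace of the curvature of $T_X$ is the Ricci endomorphism. We obtain
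\[
0\leq m\int_X\tau(\Ric\omega)\,\omega^n+n\,L\cdot H^{n-1}.
\]
By construction $\Ric\omega=\sum d_i\theta_{i,\delta}-\alpha$, where $\theta_{i,\delta}=\theta_i+dd^c\log(|s_i|^2+\delta)$. Thus
\begin{equation}\label{eq_CW}
\int_X\tau(\alpha)\,\omega^n\leq\frac nm\,L\cdot H^{n-1}+\sum_i d_i\int_X\tau(\theta_{i,\delta})\,\omega^n.
\end{equation}

\medskip
{\bf Step 2.} We estimate the contribution of an arbitrary component $D_i$.

A direct computation gives $\theta_{i,\delta}=\beta_\delta+\chi_\delta\theta_i$, where
\[
\chi_\delta=\frac{\delta}{|s_i|^2+\delta},\qquad
\beta_\delta=\frac{\sqrt{-1}}{2\pi}\,\frac{\delta\,\langle\nabla s_i,\nabla s_i\rangle}{(|s_i|^2+\delta)^2}\geq0,
\]
and $\nabla$ is the Chern connection. Fix a K\"ahler form $\omega_X$ with $-\omega_X\leq\theta_i\leq\omega_X$, and set
\[
e_\delta=n\int_X\chi_\delta\,\omega_X\wedge\omega^{n-1}.
\]
We have $0\leq\chi_\delta\leq1$, and $\chi_\delta\to0$ locally uniformly away from $D_i$. By (M3), the measures $\omega_X\wedge\omega^{n-1}$ converge weakly to a measure with no mass on $D_i$. Hence $e_\delta\to0$.

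By \eqref{eq_tau}, the integrals of $\tau(\theta_{i,\delta})\,\omega^n$ and of $\tau(\beta_\delta)\,\omega^n$ differ by at most $e_\delta$, and
\[
0\leq\int_X\tau(\beta_\delta)\,\omega^n\leq n\int_X\beta_\delta\wedge\omega^{n-1}\leq n\,D_i\cdot H^{n-1}+e_\delta.
\]
So in the limit, a component with $d_i<0$ contributes at most $0$ to \eqref{eq_CW}, and a component with $d_i>0$ contributes at most $nd_i\,D_i\cdot H^{n-1}$. This proves the proposition in type (T).

\medskip
{\bf Step 3.} In type (F), it remains to show that $\int_X\tau(\beta_\delta)\,\omega^n\to0$ when $D_i$ is invariant.

Let $U$ be an open neighbourhood of ${\rm Sing}\,\F$. On the compact set $X\setminus U$, the sheaf $T_\F$ is a subbundle tangent to $D_i$. So $|\nabla_vs_i|\leq C_U|s_i|\,|v|_{\omega_X}$ there for all $v\in T_\F$, and consequently
\[
\beta_\delta|_{T_\F}\leq C'_U\,\chi_\delta\,\omega_X|_{T_\F}.
\]
Since $\tau(\beta_\delta)$ depends only on this restriction, the integral over $X\setminus U$ is at most $C'_Ue_\delta$, which tends to $0$.

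On $U$ we use that $0\leq\beta_\delta\leq\theta_{i,\delta}+\omega_X$. The closed positive forms on the right converge weakly to $[D_i]+\omega_X$. By (M3),
\[
\limsup_{\delta\to0}\int_U\tau(\beta_\delta)\,\omega^n\leq n\int_{\overline U}([D_i]+\omega_X)\wedge\omega_0^{n-1}.
\]
The measure on the right puts no mass on ${\rm Sing}\,\F$. Indeed, $\omega_0$ has continuous potentials, and $D_i\cap{\rm Sing}\,\F$ is a proper analytic subset of the manifold $D_i$. Shrinking $U$ completes the proof.
\end{proof}

We now pass from ample to big classes.

\begin{proposition}\label{prop_big}
Let $G$ be a big divisor on $X$. Then there are an approximation $(\pi_j,H_j)$ of $G$ and K\"ahler forms $\omega_j$ in the classes $H_j$ such that
\begin{enumerate}
\item $\|\omega_j^n/H_j^n-\mu_\alpha\|\to0$; and
\item $\limsup_j\int\tau_{\omega_j}(\alpha)\,\omega_j^n\leq d_G(M)$.
\end{enumerate}
Here we identify $Y_j$ with $X$ away from sets of measure zero.
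\end{proposition}

\begin{proof}
Take the approximation of Proposition~\ref{prop_fujita}, with $H_j$ ample and $\pi_j$ a log resolution of $(X,D)$. Apply Proposition~\ref{prop_ample} to the triple on $Y_j$ given by Lemma~\ref{lem_pullback}, with the form $\pi_j^*\alpha$. Taking $\delta$ small enough, we find $\omega_j$ such that the norm in (1) is at most $1/j$ and
\[
\int\tau_{\omega_j}(\alpha)\,\omega_j^n\leq n\,(\pi_j^*M+2K_{Y_j/X})\cdot H_j^{n-1}+\frac1j.
\]
By Lemma~\ref{lem_derivative} and Proposition~\ref{prop_fujita}, the right hand side tends to $d_G(M)$.
\end{proof}

The following consequence is a case of \cite{CP}.

\begin{corollary}\label{cor_psef}
The divisor $M$ is pseudo-effective.
\end{corollary}

\begin{proof}
By Proposition~\ref{prop_big}, \eqref{eq_tau} and continuity, $d_G(M)\geq0$ for every big class $G$. Let $A$ be ample and set $v(\epsilon)=\vol(M+\epsilon A)$. Whenever $\epsilon>0$ and $G=M+\epsilon A$ is big, we have
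\[
\epsilon v'(\epsilon)=nv(\epsilon)-d_G(M)\leq nv(\epsilon).
\]
So $v(\epsilon)/\epsilon^n$ does not decrease as $\epsilon$ decreases. By continuity, $v(\epsilon)>0$ for all $\epsilon>0$.
\end{proof}

\section{Positivity of the moduli part}

\subsection{The volume inequality}

\begin{proposition}\label{prop_volume}
Let $(X,D,\sigma)$ be a triple of degree $p$ with moduli part $M$, and suppose that $P=K_X+D$ is ample. Then $\vol(P+tM)\geq(1+t)^pP^n$ for all $t\geq0$.
\end{proposition}

\begin{proof}
{\bf Step 1.} Given $\eta>0$, we find a K\"ahler form $\alpha$ in the class $P$ with $\|\alpha^n/P^n-\mu_\alpha\|<\eta$.

Fix a K\"ahler form $\alpha_0$ in this class, and use (M1) to solve
\[
(\alpha_0+dd^cu_\delta)^n=e^{u_\delta}\mu_{\alpha_0,\delta}.
\]
By Jensen's inequality, $\int u_\delta\,d\mu_{\alpha_0,\delta}\leq\log P^n$. The $\alpha_0$-plurisubharmonic functions with supremum $0$ are bounded in every $L^q$, and the densities of the $\mu_{\alpha_0,\delta}$ are bounded in $L^{q'}$ for some $q'>1$. So H\"older's inequality bounds $\sup u_\delta$ from above, uniformly as $\delta\to0$. It follows that
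\[
\|e^{u_\delta}\mu_{\alpha_0,\delta}-e^{u_\delta}\mu_{\alpha_0}\|\to0.
\]
For $\alpha=\alpha_0+dd^cu_\delta$, the first of these measures is $\alpha^n$ and the second is proportional to $\mu_\alpha$. Thus it suffices to take $\delta$ small.

\medskip
{\bf Step 2.} We compare $\alpha$ with the metrics of Proposition~\ref{prop_big}.

By continuity we may assume that $t$ is rational. By Corollary~\ref{cor_psef}, $G=P+tM$ is big. Let $H_j$ and $\omega_j$ be given by Proposition~\ref{prop_big} for $G$ and $\alpha$. Let $a_1\leq\dots\leq a_n$ be the eigenvalues of $\alpha$ with respect to $\omega_j$. We apply the arithmetic--geometric mean inequality to the $n$ numbers
\begin{equation}\label{eq_numbers}
(1+t)a_1,\ \dots,\ (1+t)a_p,\ a_{p+1},\ \dots,\ a_n.
\end{equation}
Together with \eqref{eq_tau}, this gives
\begin{equation}\label{eq_AMGM}
(1+t)^{p/n}\Bigl(\frac{\alpha^n}{\omega_j^n}\Bigr)^{1/n}\leq\frac1n\bigl(\tr_{\omega_j}\alpha+t\,\tau_{\omega_j}(\alpha)\bigr).
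\end{equation}

We integrate \eqref{eq_AMGM} against $\omega_j^n$. By Lemma~\ref{lem_derivative} and Proposition~\ref{prop_big}, the upper limit of the right hand side is at most
\[
\tfrac1n\bigl(d_G(P)+t\,d_G(M)\bigr)=\tfrac1n\,d_G(G)=\vol(G).
\]
For the left hand side, note that any two probability measures $\lambda,\lambda'$ satisfy
\[
\int\lambda^{1/n}\lambda'^{\,1-1/n}\geq\int\min(\lambda,\lambda')\geq1-\|\lambda-\lambda'\|.
\]
We take $\lambda=\alpha^n/P^n$ and $\lambda'=\omega_j^n/H_j^n$ and let $j\to\infty$. The result is
\[
(1-\eta)\,(1+t)^{p/n}\,(P^n)^{1/n}\vol(G)^{1-1/n}\leq\vol(G).
\]
Letting $\eta\to0$ proves the proposition.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_vol} and of Theorem~\ref{thm_tensor}(1)]
In Theorem~\ref{thm_vol} we may assume that $K_X+B$ is big. Replace $X$ by a log resolution, and $B$ by the sum of its strict transform and the reduced exceptional divisor. This preserves the right hand side of the inequality. It does not increase the left hand side, because the new divisor $K_X+B+tM$ pushes forward to the old one. By continuity of the volume we may then decrease $B$ slightly, so that its coefficients are less than $1$. Now $(X,B,\sigma)$ is a triple of type (F) and degree $p=r$, where $\sigma$ is the Pfaff field.

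In Theorem~\ref{thm_tensor}(1) we may assume that $K_X$ is big, and we set $B=0$. Let $e=\rk\mathcal Q$. The quotient map induces a non-zero map $(\Omega^p_X)^{\otimes me}\to\det\mathcal Q$. This is a section $\sigma$ making $(X,0,\sigma)$ a triple of type (T) and degree $p$, with moduli part $M$.

In both cases, fix $\eta>0$. Fujita's approximation theorem gives a log resolution $\pi\colon Y\to X$ and a divisor $N\geq0$ such that $P=\pi^*(K_X+B)-N$ is ample and $P^n\geq\vol(K_X+B)-\eta$. Let $(Y,B_Y,\sigma_Y)$ be the triple of Lemma~\ref{lem_pullback}. After blowing up further and perturbing $N$, we may assume that ${\rm Supp}\,B_Y\cup{\rm Supp}\,N$ has simple normal crossings.

Then $(Y,B_Y-N,\sigma_Y)$ is a triple with $K_Y+B_Y-N=P$, and its moduli part $M'$ satisfies $\pi_*M'\leq M$. By Proposition~\ref{prop_volume},
\[
\vol(K_X+B+tM)\geq\vol(P+tM')\geq(1+t)^p\bigl(\vol(K_X+B)-\eta\bigr).
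\]
We conclude by letting $\eta\to0$.
\end{proof}

\subsection{Intermediate Kodaira dimension}

\begin{proposition}\label{prop_nu}
Let $(X,D,\sigma)$ be a triple of degree $p$ with moduli part $M$. Suppose that a positive multiple of $K_X+D$ is linearly equivalent to the pull-back of a hyperplane under a morphism $g\colon X\to\mathbb P^N$. Let $k$ be the generic rank of $dg|_{T_\F}$ in type {\rm(F)}, and let $k=p+\dim g(X)-n$ in type {\rm(T)}. Then $M$ is pseudo-effective and $\nu(M)\geq k$.
\end{proposition}

\begin{proof}
Let $\alpha$ be the multiple of $g^*\omega_{FS}$ which represents $K_X+D$. By Corollary~\ref{cor_psef}, $M$ is pseudo-effective, so we may assume that $k\geq1$. Fix an ample divisor $A$ and a K\"ahler form $\omega_A$ in its class.

On a dense Zariski open set, disjoint from ${\rm Supp}\,D$ and from the zeros of $\sigma$, we define a smooth subbundle $V\subset T_X$ as follows. In type (F), $V$ is the $\omega_A$-orthogonal complement of $T_\F\cap\ker dg$ in $T_\F$, and has rank $k$. In type (T), $V$ is the $\omega_A$-orthogonal complement of $\ker dg$, and has rank $\dim g(X)$. Choose a compact subset $K$ of this open set with $\mu_\alpha(K)\geq2/3$. There is $c>0$ such that on $K$
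\[
\alpha|_V\geq c\,\omega_A|_V\qquad\text{and}\qquad\omega_A^n\geq c\,\mu_\alpha.
\]

Let $\epsilon>0$ be rational, and apply Proposition~\ref{prop_big} to $G=M+\epsilon A$. We have
\[
d_G(M)=n\vol(G)-\epsilon\,d_G(A)\leq n\vol(G).
\]
So the non-negative function $\tau_{\omega_j}(\alpha)$ has mean at most $n+o(1)$ with respect to $\omega_j^n/H_j^n$. By Markov's inequality and item (1) of Proposition~\ref{prop_big}, for $j\gg0$ the set $S=\{\tau_{\omega_j}(\alpha)\leq4n\}$ satisfies $\mu_\alpha(S)\geq2/3$. Hence $\mu_\alpha(S\cap K)\geq1/3$.

At each point of $S\cap K$ there is a $p$-dimensional subspace of $T_X$ on which $\alpha\leq4n\,\omega_j$. In type (F) we take $T_\F$. In type (T) we take the span of the first $p$ eigenvectors of $\alpha$ with respect to $\omega_j$, and use \eqref{eq_tau}. In both cases this subspace meets $V$ in dimension at least $k$, and on the intersection $\omega_j\geq\frac{c}{4n}\omega_A$.

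By the min--max principle, at least $k$ eigenvalues of $\omega_j$ with respect to $\omega_A$ are then at least $c/4n$. Integrating $\omega_j^k\wedge\omega_A^{n-k}$ over $S\cap K$, we obtain
\[
H_j^k\cdot(\pi_j^*A)^{n-k}\geq\binom nk^{-1}\Bigl(\frac c{4n}\Bigr)^k\,\frac c3.
\]
This bound does not depend on $\epsilon$. Moreover, $\pi_j^*(M+2\epsilon A)-H_j$ is pseudo-effective for $j\gg0$. Therefore $\nu(M)\geq k$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_nu} and of Theorem~\ref{thm_tensor}(2)]
In Theorem~\ref{thm_tensor}(2) we set $B=0$ and define $\sigma$ as in the proof of item (1).

Choose $l>0$ such that $|l(K_X+B)|$ defines the Iitaka fibration. Let $\pi\colon Y\to X$ be a log resolution of $(X,B)$ and of this linear system. Write $K_Y+B_Y=\pi^*(K_X+B)$, and let $lN$ be the fixed part of the pulled back system.

Then $(Y,B_Y-N,\sigma_Y)$ is a triple, where $\sigma_Y$ is the Pfaff field of the induced foliation, or the lift of $\sigma$ given by Lemma~\ref{lem_pullback}. The system $|l(K_Y+B_Y-N)|$ is free and defines the Iitaka fibration. The moduli part $M'$ of this triple satisfies $\pi_*M'\leq M$. Both statements now follow from Proposition~\ref{prop_nu} and \eqref{eq_nu_push}.
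\end{proof}

\section{The case of equality}\label{s_equality}

\begin{proof}[Proof of Theorem~\ref{thm_equality}]
Let $\alpha$ be the K\"ahler--Einstein form in the class $K_X$, and let $\sigma$ be the Pfaff field of $\F$. For the triple $(X,0,\sigma)$ we have $M=K_\F$ and $\mu_\alpha=\alpha^n/K_X^n$.

Suppose that (3) holds. Then $\alpha=\alpha_1+\alpha_2$, where $\alpha_1$ and $\alpha_2$ are closed semi-positive forms of ranks $r$ and $n-r$. They represent $K_\F$ and $K_X-K_\F$ respectively, and (2) follows.

Suppose that (2) holds. As $K_\F$ is nef of numerical dimension $r$, the product of $K_\F^{r+1}$ with any $n-r-1$ divisors vanishes. Write $K_X+tK_\F=(1+t)K_\F+(K_X-K_\F)$ and expand. Only one term survives:
\[
(K_X+tK_\F)^n=\binom nr(1+t)^r\,K_\F^r\cdot(K_X-K_\F)^{n-r}.
\]
This gives (1) for every $t$.

From now on suppose that (1) holds, and set $G=K_X+tK_\F$. If $t$ is irrational, Proposition~\ref{prop_big} still applies to $G$, by (V1) and a diagonal argument. The proof of Lemma~\ref{lem_derivative} applies without change. Let $H_j$ and $\omega_j$ be given by that proposition.

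\medskip
{\bf Step 1.} We construct a closed positive current $T$ in the class $G$ with $T\geq\alpha$ and $\int_XT_{ac}^n\geq\vol(G)$.

By (1) and item (1) of Proposition~\ref{prop_big}, the functions $\omega_j^n/\alpha^n$ converge to $(1+t)^r$ in $L^1(\alpha^n)$. So the geometric mean of the numbers \eqref{eq_numbers}, with $p=r$, tends to $1$ in measure. Moreover, the estimates following \eqref{eq_AMGM} hold with $\eta=0$. They show that the integrals of both sides of \eqref{eq_AMGM} against $\omega_j^n$ tend to $\vol(G)$. So the arithmetic mean also tends to $1$ in measure.

After passing to a subsequence, each of the numbers \eqref{eq_numbers} therefore tends to $1$ almost everywhere. In particular the smallest eigenvalue $1/a_n$ of $\omega_j$ with respect to $\alpha$ tends to $1$ almost everywhere.

Choose closed positive currents $S_j$ in the pseudo-effective classes $\pi_j^*G_j-H_j$. A subsequence of the currents $\pi_{j*}(\omega_j+S_j)$ converges weakly to a closed positive current $T$ in the class $G$. Fatou's lemma gives $T\geq\alpha$, and (V5) gives $T_{ac}^n\geq(1+t)^r\alpha^n$.

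\medskip
{\bf Step 2.} We show that $K_\F$ is nef.

Suppose not. By (V3) there is a prime divisor $E$ on a smooth model $\pi\colon Y\to X$ such that $c=t\,o_E(K_\F)>0$. The current $T-\alpha$ is positive and lies in the class $tK_\F$. So $\pi^*T-c[E]\geq0$ by (V3). Then (V5) and Step 1 give
\[
\vol(\pi^*G-cE)\geq\int_XT_{ac}^n\geq\vol(G).
\]
On the other hand, $K_X+sK_\F$ is ample for $0<s\ll t$. Hence
\[
o_E(G)\leq(t-s)\,o_E(K_\F)<c,
\]
which contradicts (V4).

\medskip
{\bf Step 3.} We show that $T_\F$ is parallel.

By Step 2, $G$ is a K\"ahler class. Let $\omega$ be the K\"ahler form in this class with $\omega^n=(1+t)^r\alpha^n$. Then $\Ric\omega=-\alpha$, and \eqref{eq_CW} reads
\[
\int_X\tau_\omega(\alpha)\,\omega^n\leq n\,K_\F\cdot G^{n-1}.
\]
For $\omega$, the left hand side of \eqref{eq_AMGM} is identically $1$, and the right hand side has mean at most $1$. So all the numbers \eqref{eq_numbers} are equal to $1$ almost everywhere. Thus $\tr_\alpha\omega=n+tr$, and integration gives
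\[
K_\F\cdot K_X^{n-1}=\frac rn\,K_X^n.
\]

In other words, the saturated subsheaf $T_\F$ has the same slope as the Hermitian--Einstein bundle $(T_X,\alpha)$. It is therefore a parallel subbundle \cite[Chapter V, \S8]{Kob}. The de Rham decomposition theorem gives (3).
\end{proof}

\begin{example}\label{ex_balls}
Let $\mathbb B^r$ be the complex ball, and let $\Gamma\subset{\rm PU}(r,1)\times{\rm PU}(r,1)$ be a torsion free irreducible cocompact lattice. Set $X=\Gamma\backslash(\mathbb B^r\times\mathbb B^r)$, and let $\F$ be the foliation tangent to the first factor. Then equality holds in Theorem~\ref{thm_vol}, and $\nu(K_\F)=r$.

It is well known that $\kappa(K_\F)=-\infty$. Indeed, the natural metric on $K_\F$ is flat along the leaves of the second factor, and these leaves are dense. By the maximum principle, the norm of a section of $lK_\F$, with $l>0$, is constant on the leaf through a point where it is maximal. So it is constant on $X$. Since $K_\F\not\equiv0$, the section vanishes.
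\end{example}

\end{document}
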